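\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\Gap}{\operatorname{Gap}}

\begin{document}

\title[Zagier's conjecture and simple geodesics on cone-tori]
{Zagier's Conjecture on Markoff Numbers and Simple Geodesics on
Hyperbolic Cone-Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of Markoff triples with entries at most $x$
is $C(\log 3x)^2+o(\log x)$, as conjectured by Zagier
\cite{zagier}. More generally, on every hyperbolic torus with one
cusp, cone point or boundary geodesic, we count the simple closed
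geodesics of length at most $L$ with error
$O(L(\log\log L/\log L)^{1/3})$, improving the error $O(L\log L)$ of
McShane and Rivin. When multiples of geodesics are included the error
is $O(L/\log L)$. This is optimal for a dense set of tori, while for
almost every torus it can be replaced by a power of $\log L$. The
proof analyzes the gaps between the tangent directions of the unit ball of the
length norm.
\end{abstract}

\maketitle

\section{{\bf Introduction}}\label{s:intro}

Don Zagier proved the following theorem on the \emph{Markoff triples},
that is, the integer solutions $1\le p\le q\le r$ of
$p^2+q^2+r^2=3pqr$.

\begin{thm}\label{thm:zagier}{\rm (Zagier \cite{zagier})}
The number $\mathcal M(x)$ of Markoff triples with $r\le x$ satisfies
\[
\mathcal M(x)=C(\log 3x)^2+O\big(\log x\,(\log\log x)^2\big),
\qquad C=0.180717\ldots
\]
\end{thm}

The factor $3$ cannot be seen at this precision. However, computations
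up to $10^{1300}$ led Zagier to expect that with this factor the error
is $o(\log x)$. If $m_1\le m_2\le\cdots$ are the largest entries of
the triples, listed once for each triple, the expectation is equivalent
to
\[
m_n\sim\tfrac13\exp\sqrt{n/C}.
\]
We refer to this statement as Zagier's conjecture.

By work of Cohn \cite{cohn}, Markoff triples describe the simple closed
geodesics on the modular torus. McShane and Rivin later used this point
of view to sharpen and extend Theorem \ref{thm:zagier}.

\begin{thm}\label{thm:mr}{\rm (McShane--Rivin \cite{mr1,mr2})}
On a once punctured hyperbolic torus, the number of simple closed
geodesics of length at most $L$ is $cL^2+O(L\log L)$, where $c>0$
depends on the torus.
\end{thm}

This gives the error $O(\log x\log\log x)$ for $\mathcal M(x)$, which
is the best previous bound known to us; see also the discussion in
\cite{gmr}. For surfaces of higher complexity the leading term is due
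to Mirzakhani \cite{mirzakhani}, and Eskin, Mirzakhani and Mohammadi
\cite{emm} saved a small power of $L$. Zagier's conjecture asks for
more than a full power of $L$ to be saved.

In this paper we prove the conjecture. The argument has a parallel in McShane's
identity \cite{mcshane} in the form given to it by Tan, Wong and Zhang
\cite{twz}. There the simple rays leaving a cusp, cone point or
boundary geodesic form a set which is very small, by the
Birman--Series theorem \cite{bs}, and whose gaps are given by explicit
functions of the complex length of the boundary. We use a similar
picture for the tangent directions of the McShane--Rivin unit ball. The
error in a lattice point count comes from boundary arcs that are nearly
parallel to a short lattice vector. The gaps force each such arc to be
short, and the smallness of the set of directions allows only a few
lattice vectors to occur. Together these facts save a factor $\log L$.
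The passage to primitive lattice points then costs only a factor
$(\log L)^{2/3}(\log\log L)^{1/3}$, as it does in the estimates of
Walfisz \cite{walfisz} and Liu \cite{liu} for sums of Euler's function.

Several ingredients are not new. The decomposition of the count into
lattice triangles is Zagier's. The norm and its corners were found by
McShane and Rivin, and the corners have been computed by Hines
\cite{hines} and Gaster \cite{gaster}. The flatness of the ball between
its corners has recently been used to bound the multiplicities of
simple lengths \cite{doan}. Our treatment of M\"obius sums follows
Walfisz and Liu. The main new point is Proposition \ref{prop:lattice}.

We state the result for Markoff triples first.

\begin{thm}\label{thm:markoff}
As $x\to\infty$,
\[
\mathcal M(x)=C(\log 3x)^2+
O\left(\log x\left(\frac{\log\log\log x}{\log\log x}\right)^{1/3}\right).
\]
Consequently $m_n\sim\frac13\exp\sqrt{n/C}$, and in particular
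$m_{n+1}/m_n\to1$.
\end{thm}

For the general statement we need some terminology.

\begin{defn}
A {\bf cone-torus} $X$ is a hyperbolic torus with exactly one cusp,
cone point of angle $\theta\in(0,2\pi)$, or boundary geodesic of length
$l>0$. As in \cite{twz}, the {\bf complex length} $L_0$ of its boundary
is $0$, $\theta i$ or $l$ respectively. We write $N(L)$ for the number
of unoriented simple closed geodesics of length at most $L$ in the
interior of $X$. We write $N^*(L)$ for the number of pairs $(k,\gamma)$
such that $\gamma$ is an interior simple closed geodesic, $k$ is a
positive integer, and $k$ times the length of $\gamma$ is at most $L$.
\end{defn}

Length defines a norm on the first homology of the torus (see
\S\ref{s:gaps}). Let $A$ be the area of its unit ball, normalized so
that the integer lattice has covolume one.

\begin{thm}\label{thm:main}
For every cone-torus,
\begin{align}
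N(L)&=\frac{3A}{\pi^2}L^2+
O\left(L\left(\frac{\log\log L}{\log L}\right)^{1/3}\right),
\label{eqn:N}\\
N^*(L)&=\frac A2L^2+O\left(\frac L{\log L}\right).\label{eqn:Nstar}
\end{align}
\end{thm}

Taking differences in (\ref{eqn:N}), we obtain the distribution of
simple lengths in short intervals.

\begin{cor}
For every cone-torus and every fixed $h>0$, the number of simple closed
geodesics with length in $(L,L+h]$ is asymptotic to $6AhL/\pi^2$.
\end{cor}

No power of $L$ can be saved in Theorem \ref{thm:main}, although much
more is true for a typical torus.

\begin{thm}\label{thm:typical}
Consider the Teichm\"uller space of cone-tori with a given $L_0$.
\begin{itemize}
\item[(i)] For a dense set of tori, neither the error in
{\rm(\ref{eqn:N})} nor the error in {\rm(\ref{eqn:Nstar})} is
$o(L/\log L)$.
\item[(ii)] For almost every torus, the error in
{\rm(\ref{eqn:Nstar})} is $O((\log L)^{10})$ and the error in
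{\rm(\ref{eqn:N})} is $O(L\exp(-c\sqrt{\log L}))$ for some $c>0$. Under
the Riemann hypothesis the latter is $O(L^{4/5+\varepsilon})$ for every
$\varepsilon>0$.
\end{itemize}
\end{thm}

\begin{rmk}~
\begin{itemize}
\item[(i)] Like Zagier, we count triples. We neither assume nor prove
that a Markoff triple is determined by its largest entry.
\item[(ii)] The bound (\ref{eqn:Nstar}) is optimal for the class of all
tori. In (\ref{eqn:N}) the best saving valid for all tori is a power of
$\log L$ with exponent between $1/3$ and $1$, and we do not determine
it.
\end{itemize}
\end{rmk}

\section{{\bf The plan of the rest of this paper}}

In \S\ref{s:gaps} we define the gaps and construct the norm. In
\S\ref{s:polygons} we replace its unit ball by a polygon with few
sides, and in \S\ref{s:sparse} we prove two estimates on the directions
of those sides. These are applied in \S\ref{s:lattice} to count all
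lattice points. The M\"obius sums needed for primitive points are
estimated in \S\ref{s:mobius}. Theorems \ref{thm:main} and
\ref{thm:markoff} are proved in \S\ref{s:proof}, and Theorem
\ref{thm:typical} in \S\ref{s:typical}.

We identify the first homology of the underlying closed torus with
$\Z^2$. We write $|u|$ for the Euclidean norm and $u\wedge v$ for the
determinant. Implied constants may depend on $X$ and on this
identification, and on nothing else unless we say so. We put
$e(z)=\exp(2\pi iz)$ and $\psi(z)=z-\lfloor z\rfloor-\frac12$.

\section{{\bf Defining the gaps and the length norm}}\label{s:gaps}

The interior simple closed geodesics of $X$ correspond to the pairs
$\pm a$ of primitive vectors of $\Z^2$. Let $\ell_a>0$ be the length of
the geodesic, and put
\[
y_a=2\cosh\frac{\ell_a}2,\qquad \kappa=\cosh\frac{L_0}4 .
\]
The number $\kappa$ is real and positive for all three kinds of
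boundary. For every basis $(a,b)$ of $\Z^2$ the trace relations read
\begin{equation}\label{eqn:trace}
y_{a+b}+y_{a-b}=y_ay_b,\qquad
y_a^2+y_b^2+y_{a+b}^2-y_ay_by_{a+b}=4-4\kappa^2 .
\end{equation}
See \cite{goldman,twz} for these standard facts.

\begin{defn}
For a primitive vector $a$, let
\[
c_a=\left(1+\frac{\kappa^2}{\sinh^2(\ell_a/2)}\right)^{1/2},
\qquad \Gap(a)=4\log c_a .
\]
We call $\Gap(a)$ the {\bf gap} at $a$.
\end{defn}

Note that $\Gap(a)=4\log\sec\varphi_a$, where
$\varphi_a=\tan^{-1}(\kappa/\sinh(\ell_a/2))$ is the gap that appears
in the generalized Weierstrass identities of \cite{twz}.

\begin{lem}\label{lem:twist}
For each basis $(a,b)$ there is a real number $t$ such that
\begin{equation}\label{eqn:twist}
\cosh\frac{\ell_{b+na}}2=c_a\cosh\frac{n\ell_a+t}2\qquad(n\in\Z).
\end{equation}
Moreover
\begin{gather}
\ell_b+\ell_{ka-b}\ge k\ell_a+\Gap(a)\qquad(k\in\Z),\label{eqn:gap}\\
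\sinh\frac{\ell_a}2\,\sinh\frac{\ell_b}2\ge\kappa.\label{eqn:collar}
\end{gather}
\end{lem}

\begin{proof}
The first relation in (\ref{eqn:trace}) gives
$y_{b+na}=\alpha e^{n\ell_a/2}+\beta e^{-n\ell_a/2}$ for some real
$\alpha,\beta$. The second gives $\alpha\beta=c_a^2$. Since
$\alpha+\beta>0$, both numbers are positive, and (\ref{eqn:twist})
follows.

For $c\ge1$ we have $c\cosh z\ge\cosh(|z|+\log c)$. Hence
$\ell_{b+na}\ge|n\ell_a+t|+2\log c_a$, and adding the cases $n=0$ and
$n=-k$ gives (\ref{eqn:gap}). Finally $\cosh(\ell_b/2)\ge c_a$, which
is (\ref{eqn:collar}).
\end{proof}

By a {\bf fan} we mean a cyclic list of primitive vectors, going once
anticlockwise around the origin, in which any two consecutive vectors
form a basis. A fan determines a function on $\R^2$ which is linear on
each of its sectors and equals $\ell_a$ at each vector $a$ of the list.

If $b$ follows $a$ in a fan, then the vector preceding $a$ is $ka-b$
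for some integer $k$. Let $\sigma_+$ and $\sigma_-$ be the linear forms
on the sectors after and before $a$. They agree on $a$, and evaluating
on $b$ gives
\begin{equation}\label{eqn:jump}
\sigma_+(u)-\sigma_-(u)=g\,(a\wedge u),\qquad
g=\ell_b+\ell_{ka-b}-k\ell_a\ge\Gap(a).
\end{equation}
So the function of any fan is convex. This recovers the norm of McShane
and Rivin for all cone-tori.

\begin{prop}
There is a norm $\|\cdot\|$ on $\R^2$ such that $\|a\|=\ell_a$ for
every primitive $a$.
\end{prop}

\begin{proof}
Any finite set of primitive vectors is contained in a fan. Hence
$\|ka\|=|k|\ell_a$ is subadditive on $\Z^2$ and extends to a seminorm
on $\R^2$. A line on which it vanished would have irrational slope.
Consecutive convergents of the slope would then give bases $(a,b)$ with
$\ell_a,\ell_b\to0$, contrary to (\ref{eqn:collar}).
\end{proof}

In particular $\ell_a\asymp|a|$, the lengths are bounded below, and
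\begin{equation}\label{eqn:gapsize}
\Gap(a)\asymp c_a^2-1\asymp e^{-\ell_a}.
\end{equation}

For a basis $(a,b)$ put $\tau=t+2\log c_a$. By (\ref{eqn:twist}),
$\ell_{b+na}-n\ell_a\to\tau$ as $n\to+\infty$. For $q>0$ and large $n$
the triangle inequality gives
$\|pa+qb\|\ge q\ell_{b+na}-(qn-p)\ell_a$. Therefore
\begin{equation}\label{eqn:tangent}
\|pa+qb\|\ge p\ell_a+q\tau\qquad(p,q\ge0).
\end{equation}

\begin{lem}\label{lem:flat}
Let $(a,b)$ be a basis with $\ell_{a+b}\ge\ell_{a-b}$. Then for all
real $p,q\ge0$,
\[
0\le p\ell_a+q\ell_b-\|pa+qb\|\ll\min(p,q)\,e^{-\ell_a-\ell_b}.
\]
\end{lem}

\begin{proof}
The hypothesis is symmetric in $a$ and $b$, so by (\ref{eqn:tangent})
it is enough to show that $\ell_b-\tau\ll e^{-\ell_a-\ell_b}$. Put
$\lambda=e^{\ell_b/2}$ and $\nu=e^{\tau/2}=c_ae^{t/2}$. The case $n=0$
of (\ref{eqn:twist}) is $\lambda+\lambda^{-1}=\nu+c_a^2\nu^{-1}$, which
we rewrite as
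\[
\frac\lambda\nu-1=\frac{c_a^2-1}{\nu^2\,(1-(\lambda\nu)^{-1})}.
\]
The hypothesis says that $t\ge0$. Thus $c_a^2\nu^{-1}\le\nu$, and so
$\nu\ge\lambda/2$. Also $\nu\ge1$, and $\lambda$ is bounded away from
$1$. By (\ref{eqn:gapsize}) the right hand side is therefore
$O(e^{-\ell_a-\ell_b})$. Since $\ell_b-\tau=2\log(\lambda/\nu)$, the
lemma follows.
\end{proof}

\section{{\bf Approximating the unit ball by polygons}}\label{s:polygons}

For $T>0$, list the primitive vectors with $\ell_a\le T$ in
anticlockwise order. Fix $T_0\geq 1$ so large that for $T\ge T_0$ any
two consecutive vectors make an acute angle. We always assume
$T\ge T_0$.

Let $P_T$ be the polygon with vertices $a/\ell_a$, where $a$ runs over
the list. It is inscribed in the unit ball. Let $A_T$ be its area and
$\|\cdot\|_T$ the norm whose unit ball it is. We denote a side of $P_T$
by the corresponding pair $(a,b)$ of consecutive vectors. Its
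{\bf form} is the linear form $\sigma$ with $\sigma(a)=\ell_a$ and
$\sigma(b)=\ell_b$, and its {\bf weight} is $w=1/(\ell_a\ell_b)$.

\begin{lem}\label{lem:polygon}
The polygon $P_T$ has $O(T^2)$ sides and the following properties.
\begin{itemize}
\item[(i)] Each side $(a,b)$ is a basis, and
$\ell_{a-b}\le T<\ell_{a+b}$.
\item[(ii)] The angle that a side subtends at the origin is comparable
to its weight $w$, and $w\ll1/T$. The weights sum to $2A_T$.
\item[(iii)] We have $\|u\|\le\|u\|_T\le(1+O(e^{-T}))\|u\|$ for all
$u$.
\item[(iv)] The exterior angle at the vertex $a/\ell_a$ is
$\gg e^{-\ell_a}$.
\end{itemize}
\end{lem}

\begin{proof}
The number of sides is $O(T^2)$ because $\ell_a\asymp|a|$.

(i) The triangle with vertices $0,a,b$ lies in the ball of radius $T$.
It contains no further lattice point, since such a point would give a
vector of the list between $a$ and $b$. So $(a,b)$ is a basis. As $a+b$
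lies between $a$ and $b$, we have $\ell_{a+b}>T$. The list contains a
vector other than $\pm a,\pm b$, and up to sign it is $pa-qb$ with
$p,q\ge1$. Now
\[
(p+q-1)(a-b)=(pa-qb)+(q-1)a+(p-1)(-b),
\]
so $\ell_{a-b}\le T$.

(ii) The sine of the angle is $1/(|a||b|)$, and the triangle over the
side has area $w/2$. Since $\ell_a+\ell_b>T$ and lengths are bounded
below, $w\ll1/T$.

(iii) On the sector of $(a,b)$ we have $\|\cdot\|_T=\sigma$. Apply (i)
and Lemma \ref{lem:flat}.

(iv) By (iii), the forms of all sides have Euclidean norm $\asymp1$. By
(\ref{eqn:jump}), the determinant of the two forms meeting at $a$ has
absolute value $g\ell_a\ge\Gap(a)\ell_a$. Now use (\ref{eqn:gapsize}).
\end{proof}

\section{{\bf Sparsity of the tangent directions}}\label{s:sparse}

The first lemma uses the gaps to show that only a short part of the
boundary of $P_T$ can be close to any one direction. The second is an
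estimate of Birman--Series type. It shows that the directions of the
sides are covered by polynomially many exponentially short intervals.

\begin{lem}\label{lem:one}
Let $e^{-T}\le\eta\le\frac12$. The sides of $P_T$ which make an angle
at most $\eta$ with a given line have total weight $O(1/\log(1/\eta))$.
\end{lem}

\begin{proof}
Since $P_T$ is convex, these sides form at most two runs of consecutive
sides. At a vertex $a/\ell_a$ interior to a run, the exterior angle is
at most $2\eta$. By Lemma \ref{lem:polygon}(iv) we then have
$\ell_a>T'$, where $T'=\log(1/\eta)-O(1)$.

If $T'<T_0$, then $\eta\gg1$ and there is nothing to prove. Otherwise
each run lies in the sector of a single side of $P_{T'}$. By Lemma
\ref{lem:polygon}(ii) its total weight is $O(1/T')$.
\end{proof}

\begin{lem}\label{lem:cover}
Let $T_0\le T'\le T$. Every side of $P_T$ makes an angle
$O(T'e^{-T'})$ with the side of $P_{T'}$ in whose sector it lies.
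\end{lem}

\begin{proof}
Let $(a,b)$ be the side of $P_{T'}$ and $\sigma'$ its form. Let
$\sigma$ be the form of the side of $P_T$. We have
$\sigma\le\|\cdot\|_T$ everywhere, so the numbers
$\alpha=\ell_a-\sigma(a)$ and $\beta=\ell_b-\sigma(b)$ are
non-negative. Take $u=pa+qb$ in the interior of the smaller sector.
Then $p,q>0$ and $\sigma(u)=\|u\|_T\ge\|u\|$. By Lemma \ref{lem:flat},
\[
p\alpha+q\beta=\sigma'(u)-\sigma(u)\ll\min(p,q)\,e^{-T'}.
\]
Hence $\alpha,\beta\ll e^{-T'}$. Since $(a,b)$ is a basis with
$|a|,|b|\ll T'$, the form $\sigma'-\sigma$ has norm $O(T'e^{-T'})$.
\end{proof}

Call a primitive vector $v$ {\bf resonant} for $P_T$ if the line it
spans makes an angle at most $|v|^{-2}$ with some side of $P_T$.

\begin{cor}\label{cor:few}
For $T\ge4T_0$, the sum of $1/|v|$ over the resonant vectors with
$|v|\le e^{T/4}$ is $O(1)$.
\end{cor}

\begin{proof}
Let $1\le H\le e^{T/4}$, and put $T'=T_0+3\log H\le T$. By Lemma
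\ref{lem:cover}, each resonant vector with $H\le|v|<2H$ makes an angle
$O(H^{-2})$ with one of the $O(T'^2)$ sides of $P_{T'}$. Two
non-parallel lattice vectors of length less than $2H$ make an angle at
least $(2H)^{-2}$. So there are $O((\log2H)^2)$ resonant vectors in
this range. Summing $(\log 2H)^2/H$ over the powers of two gives the
result.
\end{proof}

\section{{\bf Counting lattice points in the polygons}}\label{s:lattice}

For $x>0$ define
\[
E_T(x)=\#\{u\in\Z^2: 0<\|u\|_T\le x\}-A_Tx^2,
\]
and define $E(x)$ in the same way from $\|\cdot\|$ and $A$.

\begin{lem}\label{lem:saw}
For all $x>0$,
\[
E_T(x)=-\sum_{(a,b)}\ \sum_{0\le q\le x/\ell_b}
\psi\left(\frac{x-q\ell_b}{\ell_a}\right)+O(T^3),
\]
where the outer sum is over the sides of $P_T$.
\end{lem}

\begin{proof}
Each non-zero lattice vector can be written uniquely as $pa+qb$, where
$(a,b)$ is a side and $p\ge1$, $q\ge0$ are integers. The side $(a,b)$
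thus contributes $\sum_q\lfloor(x-q\ell_b)/\ell_a\rfloor$ points. Use
$\lfloor z\rfloor=z-\frac12-\psi(z)$ together with
\[
\sum_{0\le q\le y}(y-q)=\frac{y^2+y}2+O(1),\qquad y=x/\ell_b .
\]
The contribution becomes
\[
\frac{x^2}{2\ell_a\ell_b}+\frac x{2\ell_a}-\frac x{2\ell_b}
-\sum_q\psi\left(\frac{x-q\ell_b}{\ell_a}\right)+O(T).
\]
Summed over the sides, the quadratic terms give $A_Tx^2$ and the linear
terms cancel.
\end{proof}

We shall use the following case of the Denjoy--Koksma inequality (see
\cite[Chapter 2]{kn}). If $r\ge1$ and $s$ are coprime integers with
$|\alpha-s/r|\le r^{-2}$, then for every real $\beta$
\begin{equation}\label{eqn:dk}
\sum_{q=0}^{r-1}\psi(\beta-q\alpha)=O(1),
\end{equation}
with an absolute constant.

\begin{prop}\label{prop:lattice}
Let $L$ be large and $3\log L\le T\le5\log L$. Then
\[
E_T(x)\ll\frac x{\log L}\qquad(\sqrt L\le x\le L).
\]
\end{prop}

\begin{proof}
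Fix a side $(a,b)$ with form $\sigma$ and weight $w$. By Dirichlet's
theorem there are coprime integers $r,s$ with
\[
1\le r\le\sqrt x,\qquad |r\ell_b/\ell_a-s|\le1/\sqrt x .
\]
Cut the inner sum of Lemma \ref{lem:saw} into blocks of $r$ consecutive
terms. By (\ref{eqn:dk}) it is $O(x/(r\ell_b)+\sqrt x)$.

Attach to the side the primitive vector $v=rb-sa$. It satisfies
\[
|\sigma(v)|\le\eta:=T/\sqrt x,\qquad |a\wedge v|=r .
\]
The two linear forms $\sigma$ and $u\mapsto(a\wedge u)/\ell_a$ have
bounded norm, and their determinant is $\pm1$. Hence
$|v|\ll\eta+r/\ell_a$. As $|v|\ge1$ and $\eta$ is small, this gives
$|v|\ll r/\ell_a$, so that $1/(r\ell_b)\ll w/|v|$. Therefore
\begin{equation}\label{eqn:sum}
E_T(x)\ll x\sum_{\rm sides}\frac w{|v|}+T^2\sqrt x+T^3 .
\end{equation}

The sides with $|v|>x^{1/4}$ contribute $O(x^{-1/4})$ to the sum in
(\ref{eqn:sum}). Suppose that $|v|\le x^{1/4}$. The side is parallel to
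the kernel of $\sigma$, so it makes an angle $O(\eta/|v|)$ with $v$.
Since $\eta|v|\le Tx^{-1/4}$ is small, $v$ is resonant, and also
$|v|\le e^{T/4}$.

By Lemma \ref{lem:one}, the sides to which any one vector $v$ is
attached have total weight $O(1/\log(1/\eta))=O(1/\log L)$. By
Corollary \ref{cor:few}, the sum in (\ref{eqn:sum}) is therefore
$O(1/\log L)$. The other two terms of (\ref{eqn:sum}) are
$O(x/\log L)$ as well.
\end{proof}

\section{{\bf Two estimates for M\"obius sums}}\label{s:mobius}

Let $\mu$ be the M\"obius function, and put
\[
\delta(K)=\sup_{y\ge K}\frac1y\Big|\sum_{m\le y}\mu(m)\Big| .
\]
By the prime number theorem, $\delta(K)\ll\exp(-c\sqrt{\log K})$ for an
absolute $c>0$. Under the Riemann hypothesis,
$\delta(K)\ll_\varepsilon K^{-1/2+\varepsilon}$.

\begin{lem}\label{lem:tail}
For $1\le K\le L$,
\[
\sum_{m>K}\mu(m)E_T(L/m)\ll L^2\delta(K)/K,
\]
and the same holds with $E$ in place of $E_T$.
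\end{lem}

\begin{proof}
The lattice points contribute
\[
\sum_{0<\|u\|_T<L/K}\ \sum_{K<m\le L/\|u\|_T}\mu(m)
\ll\delta(K)\sum_{0<\|u\|_T<L/K}\frac L{\|u\|_T}
\ll\frac{L^2\delta(K)}K .
\]
The area contributes $-A_TL^2\sum_{m>K}\mu(m)m^{-2}$, which satisfies
the same bound by partial summation. The proof for $E$ is identical.
\end{proof}

The second estimate is of the kind used in \cite{walfisz,liu}. We
derive the form that we need from three standard results.

\begin{itemize}
\item[(a)] There is an absolute $c>0$ such that, for $Z\ge R\ge2$ and
any interval $J\subset(R,2R]$,
\[
\sum_{n\in J}e(Z/n)\ll
R\exp\left(-c\,\frac{(\log R)^3}{(\log Z)^2}\right)+\frac{R^2}Z .
\]
For $Z\ge R^5$ this is Vinogradov's estimate \cite[Theorem 8.25]{ik}.
For smaller $Z$ it follows from the derivative tests of van der Corput
\cite[Chapter 8]{ik}. For $0<Z<R$ the bound $O(R^2/Z)$ is trivial.

\item[(b)] (Vaughan's identity \cite[Proposition 13.5]{ik}.) For
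$m>U\ge1$,
\[
\mu(m)=-\sum_{\substack{jk\mid m\\ j,k\le U}}\mu(j)\mu(k)
+\sum_{\substack{jk\mid m\\ j,k>U}}\mu(j)\mu(k).
\]

\item[(c)] (Vaaler \cite{vaaler}.) For $H\ge1$ there are coefficients
$\alpha_h\ll1/|h|$ and $\beta_h\ll1/H$ such that, for all real $z$,
\[
\Big|\psi(z)-\sum_{1\le|h|\le H}\alpha_he(hz)\Big|
\le\sum_{|h|\le H}\beta_he(hz).
\]
\end{itemize}

\begin{lem}\label{lem:middle}
There is an absolute constant $B\ge4$ with the following property. Let
$L$ be large, and put
\[
K_0=\exp\big(B(\log L)^{2/3}(\log\log L)^{1/3}\big),\qquad
K_1=L/(\log L)^B .
\]
Suppose that $K_0\le K\le K_1$ and $L/(\log L)^2\le Y\le L\log L$. Then
for every real $\beta$ and every interval $I\subset(K,2K]$,
\[
\sum_{m\in I}\mu(m)\,\psi\left(\frac Ym+\beta\right)
\ll\frac K{(\log L)^4}.
\]
\end{lem}

\begin{proof}
Apply (c) with $H=(\log L)^4$. It is then enough to show that the two
sums
\[
S_0=\sum_{m\in I}e(Z/m),\qquad S_1=\sum_{m\in I}\mu(m)e(Z/m)
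\]
are $O(K(\log L)^{-5})$ whenever $Y\le Z\le HY$. Put
\[
\Delta_0=\exp\left(-c'\frac{(\log K)^3}{(\log L)^2}\right),\qquad
\Delta=\Delta_0+\frac KZ+K^{-1/3},
\]
where $c'>0$ is a small absolute constant. By (a), $S_0\ll K\Delta$.

For $S_1$ use (b) with $U=K^{1/3}$, and write $d(n)$ for the number of
divisors of $n$. By (a), the first term of (b) contributes
\[
\ll\sum_{k\le U^2}d(k)\,\Big|\sum_{n:\,kn\in I}
e\Big(\frac{Z}{kn}\Big)\Big|
\ll\sum_{k\le U^2}d(k)\frac Kk\,\Delta\ll K(\log K)^2\Delta .
\]

The second term of (b) contributes $O(\log K)$ sums of the form
\[
W=\sum_{R<j\le2R}\ \sum_{\substack{S<n\le2S\\ jn\in I}}
\mu(j)f(n)\,e\Big(\frac Z{jn}\Big),
\]
where $|f(n)|\le d(n)$, $R,S\ge U$ and $RS\asymp K$. The
Cauchy--Schwarz inequality in $n$ gives
\[
|W|^2\ll S(\log K)^3\sum_{j,j'}\Big|\sum_{n}
e\Big(\frac Zn\Big(\frac1j-\frac1{j'}\Big)\Big)\Big|,
\]
where for each pair $j,j'$ the variable $n$ runs over a subinterval of
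$(S,2S]$. The pairs with $j=j'$ contribute $O(RS)$ to the double sum.
For $j\ne j'$, estimate (a) bounds the sum over $n$ by
$O(S\Delta_0+S^2R^2/(Z|j-j'|))$. Hence
\[
|W|^2\ll K^2(\log K)^3\left(\frac1R+\Delta_0+\frac{K\log K}Z\right)
\ll K^2(\log K)^4\Delta .
\]

Altogether $S_0,S_1\ll K(\log L)^3\Delta^{1/2}$. The hypotheses give
\[
\Delta\le(\log L)^{-c'B^3}+(\log L)^{2-B}+K_0^{-1/3},
\]
and this is $O((\log L)^{-16})$ if $B$ is large enough.
\end{proof}

\section{{\bf Proof of Theorems}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N_T$ and $N_T^*$ be the counting functions obtained by using
$\|\cdot\|_T$ in place of $\|\cdot\|$. Thus $2N_T(L)$ counts primitive
vectors, and $2N_T^*(L)=A_TL^2+E_T(L)$ counts all non-zero lattice
vectors.

Take $T=4\log L$. By Lemma \ref{lem:polygon}(iii) there is
$L'=L+O(L^{-3})$ such that
\begin{equation}\label{eqn:sandwich}
N_T(L)\le N(L)\le N_T(L'),\qquad N_T^*(L)\le N^*(L)\le N_T^*(L'),
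\end{equation}
and also $A-A_T\ll L^{-4}$. So it suffices to prove the two estimates
for $N_T$ and $N_T^*$, with $A_T$ in place of $A$, uniformly for
$3\log L\le T\le5\log L$. For $N_T^*$ this is Proposition
\ref{prop:lattice}.

For $N_T$, M\"obius inversion gives
\[
2N_T(L)=\frac{6A_T}{\pi^2}L^2+\sum_{m\ge1}\mu(m)E_T(L/m).
\]
We split the sum at the numbers $K_0$ and $K_1$ of Lemma
\ref{lem:middle}.

\medskip
{\it Case} 1. $m\le K_0$. Here $L/m\ge\sqrt L$. By Proposition
\ref{prop:lattice} these terms contribute
\[
\ll\frac L{\log L}\sum_{m\le K_0}\frac1m
\ll L\left(\frac{\log\log L}{\log L}\right)^{1/3}.
\]

{\it Case} 2. $K_0<m\le K_1$. Insert the formula of Lemma
\ref{lem:saw}. Its error term contributes $O(T^3K_1)=O(L/\log L)$.
Divide the range of $m$ into $O(\log L)$ intervals, each contained in
some $(K,2K]$ with $K_0\le K\le K_1$.

Fix such an interval and a side $(a,b)$. Only $O(L/K)$ values of $q$
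occur. For each of them the condition $q\le L/(m\ell_b)$ restricts $m$
to a subinterval $I$, and the sum over $m$ is
\[
\sum_{m\in I}\mu(m)\,
\psi\left(\frac{L/\ell_a}m-\frac{q\ell_b}{\ell_a}\right).
\]
Since $1\ll\ell_a\le T$, Lemma \ref{lem:middle} applies and bounds this
by $O(K(\log L)^{-4})$. There are $O(T^2)$ sides, so the total is
\[
\ll\log L\cdot T^2\cdot\frac L{(\log L)^4}\ll\frac L{\log L}.
\]

{\it Case} 3. $m>K_1$. By Lemma \ref{lem:tail} these terms contribute
$O(L(\log L)^B\delta(K_1))$, which is $O(L/\log L)$.

\medskip
Adding the three contributions proves (\ref{eqn:N}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:markoff}]
Let $X$ be the modular torus, for which $\kappa=1$ and
$y_a=y_b=y_{a+b}=3$ for some basis. By (\ref{eqn:trace}) and Markoff's
descent, the numbers $y_a/3$ are the Markoff numbers \cite{cohn}. Each
of the triples $(1,1,1)$ and $(1,1,2)$ accounts, through its largest
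entry, for three simple closed geodesics. Every other triple accounts
for six. Hence for $x\ge2$
\[
6\mathcal M(x)-6=N(L),\qquad
L=2\cosh^{-1}\frac{3x}2=2\log3x+O(x^{-2}).
\]
Now (\ref{eqn:N}) gives the stated estimate with the constant
$2A/\pi^2$, which must equal $C$ by Theorem \ref{thm:zagier}.

Since $\mathcal M(m_n-1)<n\le\mathcal M(m_n)$, we obtain
$n=C(\log3m_n)^2+o(\log m_n)$. Taking square roots gives
$\log3m_n=\sqrt{n/C}+o(1)$, and the remaining assertions follow.
\end{proof}

\section{{\bf Exceptional and typical tori}}\label{s:typical}

For any basis $(a,b)$, the numbers $\ell_a>0$ and $t\in\R$ of Lemma
\ref{lem:twist} are Fenchel--Nielsen coordinates on the Teichm\"uller
space. By (\ref{eqn:twist}),
\[
d\ell_a\,dt=\frac{4\,dy_a\,dy_b}{|y_{a+b}-y_{a-b}|}.
\]
This measure is unchanged by $b\mapsto b+a$, by changes of sign and by
interchanging $a$ and $b$. So it does not depend on the basis, and
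``almost every'' refers to it.

\begin{proof}[Proof of Theorem \ref{thm:typical}(i)]
Fix a basis $(a,b)$. Since $\tau=t+2\log c_a$ and $c_a$ depends only on
$\ell_a$, the tori for which $\tau/\ell_a$ is rational are dense. Take
one of them, and write $\tau/\ell_a=s/r$ in lowest terms with $r>0$.

By (\ref{eqn:twist}), $\ell_{b+na}=n\ell_a+\tau+O(e^{-n\ell_a})$ as
$n\to+\infty$. The triangle inequality and (\ref{eqn:tangent}) then
give
\[
\|pa+qb\|=p\ell_a+q\tau+O(qe^{-n\ell_a})\qquad(p\ge nq\ge0).
\]
Let $j$ be a large prime and $n=\lceil2\log j/\ell_a\rceil$. Consider
the integer solutions of
\[
rp+sq=j,\qquad 1\le q\le\epsilon j/\log j,
\]
where $\epsilon>0$ is fixed and small enough to ensure $p\ge nq$. There
are $\gg j/\log j$ solutions, and each is primitive because $j$ is
prime and $q<j$. All the corresponding geodesics have length $L+O(1/L)$,
where $L=j\ell_a/r$.

Thus $N$ and $N^*$ increase by $\gg L/\log L$ over an interval on which
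their main terms increase by $O(1)$. At one end of this interval the
error must be $\gg L/\log L$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:typical}(ii)]
Fix a compact subset $\mathcal K$ of the Teichm\"uller space. For a
basis $(a,b)$ put $R=\max(|a|,|b|)$. For an integer $r\ge1$, let
$\Omega(a,b,r)$ be the set of tori in $\mathcal K$ for which
\begin{equation}\label{eqn:acute}
\ell_{a+b}\ge\ell_{a-b},\qquad
\sinh\frac{\ell_a}2\,\sinh\frac{\ell_b}2\ge2\kappa,
\end{equation}
and
\[
{\rm dist}\left(\frac{r\ell_b}{\ell_a},\Z\right)\le
\eta:=\frac1{R^5\,r\,(\log 3r)^2}.
\]

Under (\ref{eqn:acute}) the pair $(\ell_a,\ell_b)$ determines the
torus, and (\ref{eqn:twist}) gives
\[
\frac{\partial t}{\partial\ell_b}=
\left(1-\frac{\kappa^2}{\sinh^2(\ell_a/2)\sinh^2(\ell_b/2)}\right)^{-1/2}
\le2 .
\]
On $\mathcal K$ we have $\ell_a,\ell_b\ll_{\mathcal K}R$. Hence
$\Omega(a,b,r)$ has measure $O_{\mathcal K}(R^2\eta)$. There are
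$O(R^2)$ bases of size at most $R$, so these measures have a finite
sum. By the Borel--Cantelli lemma, almost every torus in $\mathcal K$
lies in only finitely many of the sets $\Omega(a,b,r)$.

Fix such a torus, let $L$ be large, and put $T=4\log L$. Every side
$(a,b)$ of $P_T$ satisfies (\ref{eqn:acute}) and has $R\asymp T$. It is
therefore not one of the finitely many exceptions. So
$\alpha=\ell_b/\ell_a$ is irrational, and each partial quotient of
$\alpha$ that follows a convergent with denominator $O(L)$ is
$O(T^7)$.

There are $O(T)$ such convergents. Cut an inner sum of Lemma
\ref{lem:saw}, with $x\le2L$, into blocks whose lengths are their
denominators, using the longest blocks first. This takes $O(T^8)$
blocks, and each contributes $O(1)$ by (\ref{eqn:dk}). Hence
$E_T(x)\ll T^{10}$ for $x\le2L$. By (\ref{eqn:sandwich}) we conclude
that $E(L)\ll(\log L)^{10}$, which is the assertion about $N^*$.

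Finally, M\"obius inversion and Lemma \ref{lem:tail} give, for
$1\le K\le L$,
\[
N(L)-\frac{3A}{\pi^2}L^2\ll K(\log L)^{10}+L^2\delta(K)/K .
\]
Take $K=L\exp(-c''\sqrt{\log L})$ with $c''>0$ small for the
unconditional bound, and $K=L^{4/5}$ for the bound under the Riemann
hypothesis.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bs} J. S. Birman and C. Series, \emph{Geodesics with bounded
intersection number on surfaces are sparsely distributed}, Topology
{\bf 24} (1985), 217--225.

\bibitem{cohn} H. Cohn, \emph{Approach to Markoff's minimal forms
through modular functions}, Ann. of Math. {\bf 61} (1955), 1--12.

\bibitem{doan} N. M. Doan et al., \emph{McShane--Rivin norm balls and
simple-length multiplicities}, preprint, 2026.

\bibitem{emm} A. Eskin, M. Mirzakhani and A. Mohammadi,
\emph{Effective counting of simple closed geodesics on hyperbolic
surfaces}, J. Eur. Math. Soc. {\bf 24} (2022).

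\bibitem{gmr} A. Gamburd, M. Magee and R. Ronan, \emph{An asymptotic
formula for integer points on Markoff--Hurwitz varieties}, Ann. of
Math. {\bf 190} (2019), 751--809.

\bibitem{gaster} J. Gaster, \emph{Boundary slopes for the Markov
ordering on relatively prime pairs}, Adv. Math. {\bf 403} (2022).

\bibitem{goldman} W. M. Goldman, \emph{The modular group action on real
$SL(2)$-characters of a one-holed torus}, Geom. Topol. {\bf 7} (2003),
443--486.

\bibitem{hines} R. Hines, \emph{An infinite product on the
Teichm\"uller space of the once-punctured torus}, preprint, 2020.

\bibitem{ik} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc. Colloq. Publ. {\bf 53}, 2004.

\bibitem{kn} L. Kuipers and H. Niederreiter, \emph{Uniform Distribution
of Sequences}, Wiley, 1974.

\bibitem{liu} H.-Q. Liu, \emph{On Euler's function}, Proc. Roy. Soc.
Edinburgh Sect. A {\bf 146} (2016), 769--775.

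\bibitem{mcshane} G. McShane, \emph{Simple geodesics and a series
constant over Teichm\"uller space}, Invent. Math. {\bf 132} (1998),
607--632.

\bibitem{mr1} G. McShane and I. Rivin, \emph{Simple curves on
hyperbolic tori}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 320}
(1995), 1523--1528.

\bibitem{mr2} G. McShane and I. Rivin, \emph{A norm on homology of
surfaces and counting simple geodesics}, Internat. Math. Res. Notices
(1995), no. 2, 61--69.

\bibitem{mirzakhani} M. Mirzakhani, \emph{Growth of the number of
simple closed geodesics on hyperbolic surfaces}, Ann. of Math.
{\bf 168} (2008), 97--125.

\bibitem{twz} S. P. Tan, Y. L. Wong and Y. Zhang, \emph{Generalizations
of McShane's identity to hyperbolic cone-surfaces}, J. Differential
Geom. {\bf 72} (2006), 73--112.

\bibitem{vaaler} J. D. Vaaler, \emph{Some extremal functions in Fourier
analysis}, Bull. Amer. Math. Soc. {\bf 12} (1985), 183--216.

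\bibitem{walfisz} A. Walfisz, \emph{Weylsche Exponentialsummen in der
neueren Zahlentheorie}, VEB Deutscher Verlag der Wissenschaften,
Berlin, 1963.

\bibitem{zagier} D. Zagier, \emph{On the number of Markoff numbers
below a given bound}, Math. Comp. {\bf 39} (1982), 709--723.

\end{thebibliography}

\end{document}
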